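\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem*{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hreg}{\h_{\mathrm{reg}}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\mmod}{\text{-}\mathrm{mod}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
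\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Isomorphisms and derived equivalences of rational Cherednik algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We classify the rational Cherednik algebras at $t=1$, for all complex reflection groups and all parameters, up to isomorphism and up to derived equivalence. Their spherical subalgebras are classified up to isomorphism. For the symmetric group this proves a conjecture of Berest, Etingof and Ginzburg.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}\label{intro} Let $W \subset GL(\h)$ be a finite complex reflection group, $H_c(W)$ its rational Cherednik algebra at $t=1$ and $U_c(W)$ the spherical subalgebra (see (\ref{defns})). This paper answers the question of when two such algebras are isomorphic, or derived equivalent, as abstract $\C$-algebras. The difficulty is that an abstract isomorphism need not respect the filtration, the triangular decomposition or category $\OO$.

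For each pointwise stabiliser $\Gamma \subset W$ of a reflecting hyperplane, the parameter $c$ determines a multiset $\kappa_\Gamma(c)$ of $|\Gamma|$ complex numbers, defined in (\ref{para}). Up to normalisation, the elements of $q_\Gamma(c) := \exp(2\pi \sqrt{-1}\,\kappa_\Gamma(c))$ are the parameters of the Hecke algebra of $W$. Given a second reflection group $W' \subset GL(\h')$, we call a group isomorphism $\varphi : W \to W'$ \textit{admissible} if it identifies the representations $\h \oplus \h^*$ and $\h' \oplus \h'^*$. If $c'$ is a parameter for $W'$ then $c' \circ \varphi$ is one for $W$. All isomorphisms and equivalences of algebras are understood to be $\C$-linear. The main result is:

\begin{thm}
Let $W$, $W'$ be complex reflection groups and $c$, $c'$ arbitrary parameters.
\begin{enumerate}
\item $D^b(H_c(W)\mmod) \simeq D^b(H_{c'}(W')\mmod)$ if and only if there is an admissible $\varphi$ such that, for every $\Gamma$, the multisets $q_\Gamma(c)$ and $q_\Gamma(c' \circ \varphi)$ are proportional.
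\item $H_c(W) \simeq H_{c'}(W')$ if and only if there are an admissible $\varphi$ and a linear character $\chi$ of $W$ such that $c = \chi \cdot (c' \circ \varphi)$.
\item $U_c(W) \simeq U_{c'}(W')$ if and only if there is an admissible $\varphi$ such that $\kappa_\Gamma(c) = \kappa_\Gamma(c' \circ \varphi)$ for every $\Gamma$.
\end{enumerate}
\end{thm}

\noindent From this we obtain the Morita classification of the simple algebras in the family.

\begin{cor}
Assume that $H_c(W)$ is simple. Then $H_{c'}(W')$ is Morita equivalent to $H_c(W)$ if and only if the condition in $(1)$ holds. The same is true of $U_{c'}(W')$ and $U_c(W)$.
\end{cor}

For $W = S_n$ the statements read as follows. We have $H_c \simeq H_{c'}$ if and only if $c' = \pm c$, and $U_c \simeq U_{c'}$ if and only if $c' \in \{c, -1-c\}$. The algebras $H_c$ and $H_{c'}$ are derived equivalent if and only if $c - c'$ or $c + c'$ is an integer. Unless $c$ is a fraction with denominator in $\{2, \dots, n\}$, this is also the criterion for Morita equivalence.

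\subsection{} For $W = S_2$ the spherical algebras are the minimal primitive quotients of $U(\mathfrak{sl}_2)$. They were classified up to isomorphism by Dixmier \cite{Di} and up to Morita equivalence by Hodges \cite{Ho}. Part $(3)$ for cyclic groups is due to Bavula and Jordan \cite{BJ}. The isomorphism and Morita classification for $S_n$ was conjectured by Berest, Etingof and Ginzburg \cite{BEG1}, who proved it for transcendental $c$ in \cite{BEG2}. The closest work to ours is by Tikaradze \cite{Ti}. He solved the Morita problem for the symplectic reflection algebras of products of finite subgroups of $SL_2(\C)$, and settled further cases for $S_n$. The strategy of attacking these problems by reduction modulo a large prime is his.

What is new in Theorem \ref{intro} is the necessity of the three conditions. Sufficiency is elementary in $(2)$, is known in $(3)$ by \cite{BC,Lo2}, and in $(1)$ rests on Losev's derived equivalences \cite{Lo1}. We do not decide which derived equivalent algebras are Morita equivalent when $H_c(W)$ is not simple.

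\subsection{} The tool that takes us to arbitrary $W$ comes from Bellamy's study \cite{Be} of the algebras at $t=0$. Using the completions of Bezrukavnikov and Etingof \cite{BE}, he showed that the fibre of the algebra at a point of a symplectic leaf is a matrix algebra over a cuspidal algebra for a parabolic subgroup. He also showed that the resulting equivalence is induction on the level of $W$-modules. At $t=1$ the algebra acquires a large centre after reduction modulo $p$, and the same argument applies along the leaves of codimension two. These leaves are visible to any derived equivalence. The $W$-characters of the simple modules lying over them determine $c$ modulo $p$, and they are transformed by a matrix that does not depend on $p$. One sign remains undetermined on each leaf, and we fix it using the class group of the centre.

\section{The rational Cherednik algebra at $t = 1$}

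\subsection{Definitions and notation}\label{defns}
Let $n = \dim \h \ge 1$ and let $\mathcal{S}$ be the set of reflections in $W$. For $s \in \mathcal S$ choose eigenvectors $\alpha_s \in \h^*$ and $\alpha_s^\vee \in \h$ for the non-trivial eigenvalues of $s$, with $\langle \alpha_s, \alpha_s^\vee \rangle = 2$. A \textit{parameter} is a conjugation invariant function $c : \mathcal{S} \to \C$. Put $V = \h \oplus \h^*$. The algebra $H_c(W) = H_c(W,\h)$ of \cite{EG} is the quotient of $T(V) \rtimes W$ by the relations
\begin{equation}\label{eq:rel}
[x,x'] = [y,y'] = 0, \qquad [y,x] = \langle x,y \rangle - \sum_{s \in \mathcal{S}} c(s) \langle \alpha_s, y \rangle \langle x, \alpha_s^\vee \rangle s
\end{equation}
for $x,x' \in \h^*$ and $y,y' \in \h$. With $e = |W|^{-1} \sum_w w$ we set $U_c(W) = e H_c(W) e$.

For a finite group $G$ we write $K(G)$ for its character ring, $\langle \cdot, \cdot \rangle$ for the standard form on $K(G)$, and $G^\vee$ for the group of linear characters. The algebra $H = H_c(W)$ is filtered with $\gr H = \C[V] \rtimes W$. So it is Noetherian of finite global dimension, and by \cite[Theorem 7]{Qu} the map $\sigma \mapsto P_\sigma := H \otimes_W \sigma$ identifies $K(W)$ with $K_0(H)$.

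\subsection{Standard isomorphisms}\label{obvious}
If $\chi \in W^\vee$ then $w \mapsto \chi(w) w$ defines an isomorphism $H_{c}(W) \simeq H_{\chi c}(W)$. Next, let $\omega$ be the symplectic form on $V$ with $\omega(y,x) = \langle x,y \rangle$, and let $\omega_s$ be its pull-back along the $s$-equivariant projection onto $\mathrm{Im}(1-s)$. The relations (\ref{eq:rel}) say that $[u,v] = \omega(u,v) - 2\sum_s c(s) \omega_s(u,v) s$ for $u,v \in V$. Any two $W$-invariant symplectic forms on $V$ are conjugate under $GL(V)^W$: take a square root of the operator relating them that is a polynomial in this operator. Therefore an admissible $\varphi$ is induced by a symplectic isomorphism $V \to V'$, and it gives
\[
H_{c' \circ \varphi}(W) \simeq H_{c'}(W'), \qquad U_{c' \circ \varphi}(W) \simeq U_{c'}(W').
\]

\subsection{Parabolic subgroups of rank one}\label{para}
Let $\A$ be the set of pointwise stabilisers of reflecting hyperplanes. Each $\Gamma \in \A$ is cyclic, of order $\ell = \ell_\Gamma$ say. It acts on an equation $\alpha_\Gamma \in \h^*$ of its hyperplane by a faithful character $\eta = \eta_\Gamma$. The restriction map
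\begin{equation}\label{eq:stanley}
W^\vee \longrightarrow \prod_{\Gamma \in \A / W} \Gamma^\vee
\end{equation}
is bijective by \cite{St}. In particular $\Res : K(W) \to K(\Gamma)$ is surjective, and so its transpose $\Ind$ is injective.

Let $\delta = 1 + \eta + \dots + \eta^{\ell-1}$ be the regular character of $\Gamma$. The restriction of $c$ to $\Gamma$ is equivalent to the linear form
\[
\lambda = \lambda_\Gamma : K(\Gamma) \to \C, \qquad \lambda(\rho) = \frac{1}{\ell} \tr_\rho \Big( 1 - 2 \sum_{1 \ne s \in \Gamma} c(s) s \Big),
\]
which is subject only to $\lambda(\delta) = 1$. Define numbers $\kappa_j$, $j \in \Z$, by
\[
\kappa_{j+1} - \kappa_j = \lambda(\eta^j), \qquad \kappa_1 + \dots + \kappa_\ell = (\ell+1)/2.
\]
Then $\kappa_{j + \ell} = \kappa_j + 1$. We let $\kappa_\Gamma(c)$ be the multiset $\{ \kappa_1, \dots, \kappa_\ell \}$. For instance, if $\Gamma = \{1,s\}$ then $\kappa_2 - \kappa_1 = \frac12 + c(s)$.

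\subsection{The affine root lattice}\label{lattice}
The form $(\rho,\rho') := \langle \rho, (2 - \eta - \eta^{-1}) \rho' \rangle$ on $K(\Gamma)$ has radical $\Z \delta$, and $Q = K(\Gamma)/\Z\delta$ is the root lattice of type $A_{\ell-1}$. Define $\beta_j \in K(\Gamma)$ by $\beta_0 = 0$ and $\beta_{j+1} - \beta_j = \eta^j$. The roots of $Q$ are the classes of $\beta_j - \beta_i$ with $i \not\equiv j \bmod \ell$, and $\lambda(\beta_j - \beta_i) = \kappa_j - \kappa_i$. The form $\langle \cdot, \cdot \rangle$ identifies the weight lattice $P = Q^*$ with the group of virtual characters of dimension zero. The map $\det : P \to \Gamma^\vee$ is onto and kills the image $(2 - \eta - \eta^{-1})K(\Gamma)$ of $Q$, so it identifies $P/Q$ with $\Gamma^\vee$.

\begin{lem}
Let $c,c'$ be parameters for $W$ with forms $\lambda,\lambda'$ on $K(\Gamma)$. Let $\theta$ be an automorphism of $K(\Gamma)$, with transpose $\theta^T$ for $\langle \cdot, \cdot \rangle$, such that
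\begin{enumerate}
\item[(a)] $\theta \delta = \delta$ and $\lambda' \circ \theta = \lambda$;
\item[(b)] $\theta$ preserves $(\cdot,\cdot)$;
\item[(c)] $\det \theta^T \rho = \det \rho$ for all $\rho \in P$.
\end{enumerate}
Then $q_\Gamma(c)$ and $q_\Gamma(c')$ are proportional. If $\theta$ also preserves dimensions, then $c = \chi c'$ on $\Gamma \setminus \{1\}$ for some $\chi \in \Gamma^\vee$.
\end{lem}

\begin{proof}
The isometry group of $Q$ is $\pm S_\ell$. The subgroup $S_\ell$ acts trivially on $P/Q$, whereas $-1$ acts trivially only when $\ell = 2$, and then $-1 \in S_2$. Hence there is a permutation $\pi$ of $\Z/\ell\Z$ with
\[
\theta(\beta_j - \beta_i) \equiv \beta_{\pi(j)} - \beta_{\pi(i)} \mod \Z\delta.
\]
Applying $\lambda'$ gives $\kappa_j - \kappa_i \equiv \kappa'_{\pi(j)} - \kappa'_{\pi(i)} \bmod \Z$, which is the first claim. Suppose that $\theta$ preserves dimensions. Taking $j = i+1$ shows that $\pi(i+1) = \pi(i) + 1$ and $\theta(\eta^i) = \eta^{\pi(i)}$. So $\theta$ is multiplication by some $\chi \in \Gamma^\vee$, and (a) becomes $\chi c' = c$.
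\end{proof}

\subsection{Dunkl operators}\label{dunkl}
Throughout, $R \subset \C$ is a finitely generated subring that we enlarge whenever convenient. It contains $1/2|W|$, the $|W|$-th roots of unity and the values of $c$. We require that $\h$, the $\alpha_s$, the $\alpha_s^\vee$ and all irreducible representations of $W$ are defined over $R$, and that distinct reflecting hyperplanes remain distinct modulo every prime of $R$. Then $H_R$ and $U_R$ are defined. Let $\kk$ be an algebraically closed field with a homomorphism $R \to \kk$. For the rest of this section we work over $\kk$, which may be $\C$.

Let $\hreg$ be the complement of the reflecting hyperplanes and let $D(\hreg)$ be the ring of crystalline differential operators on it. Put $\D = D(\hreg) \rtimes W$. Let $e_j \in \kk\Gamma$ be the idempotent of $\eta^j$ and set $k_j = \ell\kappa_j - j$, which depends only on $j$ modulo $\ell$. Since $k_1 + \dots + k_\ell = 0$, the element
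\[
k_\Gamma := \sum_{j=1}^\ell k_j e_j = \sum_{1 \ne s \in \Gamma} \frac{2c(s)}{1 - \eta(s)}\, s
\]
does not involve $1 \in \Gamma$. The operators
\[
D_y = \partial_y + \sum_{\Gamma \in \A} \frac{\langle \alpha_\Gamma, y \rangle}{\alpha_\Gamma}\, k_\Gamma
\]
differ from the usual Dunkl operators by a closed $W$-invariant one-form. So $y \mapsto D_y$ defines a homomorphism $H \to \D$, first over $R$ and then over $\kk$. Taking symbols shows that it is injective and that $\gr H = \kk[V] \rtimes W$ for the filtration by order. We regard $H$ as a subalgebra of $\D$.

In the same way $H_c(\Gamma,\h) \subset \D$, with Dunkl operators $D_y^\Gamma$. We have $H_c(\Gamma,\h) = D(\h^\Gamma) \otimes H_0$. The rank one algebra $H_0$ is generated by $\Gamma$, $x = \alpha_\Gamma$ and $y = \partial + x^{-1} k_\Gamma$, where $\partial = \partial/\partial x$. It contains $E := x\partial = xy - k_\Gamma$, and it is spanned by the elements $x^m E^i e_j$ and $y^m E^i e_j$. From $x e_j = e_{j+1} x$ and $Ex = x(E+1)$ we get, by induction on $m$,
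\begin{equation}\label{eq:xy}
x^m y^m e_a = \prod_{i=0}^{m-1} (E - a + \ell \kappa_{a-i})\, e_a \qquad (a \in \Z).
\end{equation}

\subsection{}\label{glue} The following is an algebraic form of the isomorphism of \cite[Theorem 3.2]{BE}. For $\Gamma \in \A$ let $\OO_\Gamma$ be obtained from $\kk[\h]$ by inverting the $\alpha_{\Gamma'}$ with $\Gamma' \neq \Gamma$. Put
\[
N_\Gamma = \bigoplus_{w \in \Gamma \backslash W} \OO_\Gamma \, H_c(\Gamma,\h)\, w \ \subset \ \D.
\]

\begin{prop}
We have $H = \bigcap_{\Gamma \in \A} N_\Gamma$.
\end{prop}

\begin{proof}
Let $N$ be the intersection. The space $N_\Gamma$ is stable under left multiplication by $\OO_\Gamma$ and by $D^\Gamma_y$, and $wN_\Gamma = N_{w\Gamma w^{-1}}$. Thus $N$ is stable under $\kk[\h]$ and $W$. Since $D_y - D_y^\Gamma \in \sum_s \OO_\Gamma s$, we also have $D_y N \subset N_\Gamma$ for every $\Gamma$. So $N$ is a left $H$-module containing $1$, and $H \subset N$.

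Conversely, the principal symbol of $u \in N$ has coefficients in $\bigcap_\Gamma \OO_\Gamma = \kk[\h]$. It is therefore the symbol of an element of $H$. Subtracting this element and using induction on the order, we get $u \in H$.
\end{proof}

\begin{cor}[cf. \cite{BC,Lo2}]
As a subalgebra of $e\D e$, the algebra $U_c(W)$ depends only on the multisets $\kappa_\Gamma(c)$.
\end{cor}

\begin{proof}
Let $u \in D(\hreg)^W$. Then $ue \in N_\Gamma$ if and only if $u e_0 \in \OO_\Gamma H_c(\Gamma,\h)$. Equivalently, $u e_0$ lies in $e_0 H_c(\Gamma,\h) e_0$ after multiplication by some power of the $\Gamma$-invariant function $\prod_{\Gamma' \ne \Gamma} \alpha_{\Gamma'}^{|\Gamma'|}$. The algebra $e_0 H_0 e_0$ is generated by $x^\ell e_0$, $E e_0$ and $y^\ell e_0$. By (\ref{eq:xy}) the last of these is $x^{-\ell} \prod_{j=1}^\ell (E + \ell\kappa_j - \ell) e_0$, which is symmetric in $\kappa_1, \dots, \kappa_\ell$.
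\end{proof}

\section{Reduction to positive characteristic}

\subsection{}\label{spread} This section contains two general facts. The first allows us to specialise a derived equivalence, and the second describes isomorphisms between quotient singularities. Write $H' = H_{c'}(W')$, and use primes for all objects attached to $H'$. By \cite{Ri}, if $H$ and $H'$ are derived equivalent then there is a \textit{standard} equivalence $F = \mathsf{X} \otimes^L_H -$, where $\mathsf{X}$ is an invertible complex of bimodules. It induces an isomorphism $\Phi : K(W) \to K(W')$ of Grothendieck groups.

\begin{lem}
If $R$ is large enough then, for every homomorphism $R \to \kk$, there is a standard equivalence $F_\kk : D^b(H_\kk\mmod) \to D^b(H'_\kk\mmod)$ such that $[F_\kk P_\sigma] = [P_{\Phi\sigma}]$ in $K_0(H'_\kk)$ for all $\sigma \in K(W)$.
\end{lem}

\begin{proof}
Let $\mathsf{Y}$ be the inverse of $\mathsf{X}$. Both complexes have cohomology that is finitely generated on each side. Since $H' \otimes H^{\mathrm{op}}$ is Noetherian of finite global dimension, they can be represented by bounded complexes of finitely generated projective bimodules. These descend to complexes $\mathsf{X}_R$ and $\mathsf{Y}_R$. After localising we may assume that $R$ is regular. Then $H_R$, $H'_R$ and their enveloping algebras have finite global dimension.

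Let $M$ be a cohomology bimodule of $\mathsf{X}_R$. By faithful flatness, $M \otimes_R \mathrm{Frac}\, R$ is finitely generated as a left module. Choose finitely many bimodule generators $m_i$ of $M$ that also generate this left module. After inverting one element of $R$, the products of the $m_i$ with a finite set of algebra generators of $H_R$ lie in $\sum_i H'_R m_i$. Then $M$ is finitely generated on the left. The same argument applies on the right, and to $\mathsf{Y}_R$. So both complexes are perfect on each side.

It follows that $\mathsf{X}_R \otimes^L_{H_R} \mathsf{Y}_R$ and $\mathsf{Y}_R \otimes^L_{H'_R} \mathsf{X}_R$ have finitely generated cohomology, and hence are perfect complexes of bimodules. Morphisms between perfect complexes commute with filtered colimits of base rings, as does $K_0$. Thus, after enlarging $R$, these two complexes are isomorphic to $H'_R$ and $H_R$, and the finitely many identities $[FP_\sigma] = [P_{\Phi\sigma}]$ with $\sigma$ irreducible hold over $R$. Now change base to $\kk$.
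\end{proof}

\subsection{}\label{lift} Let $\kk$ be as in (\ref{dunkl}), for both $W$ and $W'$. Put $X = V_\kk/W$, and let $X_\Gamma \subset X$ be the image of $V_\kk^\Gamma$. The group $W$ acts freely on $V_\kk$ in codimension one. So the smooth locus of $X$ is the image of the free locus, and $\Cl(X) = W^\vee$, where $\chi$ corresponds to the module $M_\chi$ of $\chi$-semi-invariants. The same descriptions hold for the completion of $X$ at the image of a vector $v$, with $W$ replaced by the stabiliser $W_v$. The map from $\Cl(X)$ to the class group of this completion is restriction of characters.

\begin{lem}
Let $\psi : X \to X'$ be an isomorphism of $\kk$-varieties. There is an admissible $\varphi : W \to W'$ such that $\psi(X_\Gamma) = X'_{\varphi(\Gamma)}$ for all $\Gamma \in \A$, and such that $\psi$ acts on class groups by $\chi \mapsto \chi \circ \varphi^{-1}$.
\end{lem}

\begin{proof}
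Let $\psi(0)$ be the image of $v' \in V'_\kk$. Completing gives $\kk[[V]]^W \simeq \kk[[V']]^{W'_{v'}}$. By Zariski--Nagata purity, the free locus in $\Spec \kk[[V]]$ is simply connected. It is therefore the universal \'etale cover of the regular locus of $\Spec \kk[[V]]^W$, and its ring of functions is $\kk[[V]]$. So the isomorphism lifts to an isomorphism $\kk[[V]] \simeq \kk[[V']]$, equivariant for some group isomorphism $\varphi : W \to W'_{v'}$. In particular $|W| \le |W'|$. By symmetry $W'_{v'} = W'$.

Passing to tangent spaces gives $\varphi^* V'_\kk \simeq V_\kk$. Since $|W|$ is invertible in $\kk$, this implies that $\varphi$ is admissible. The lift matches the fixed loci of $\Gamma$ and $\varphi(\Gamma)$, and it matches $\chi$-semi-invariants with $\chi \circ \varphi^{-1}$-semi-invariants. Hence the irreducible varieties $\psi(X_\Gamma)$ and $X'_{\varphi(\Gamma)}$ have the same germ at $\psi(0)$, so they are equal. The last claim follows because $\Cl(X')$ equals the class group of the completion at $\psi(0)$.
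\end{proof}

\section{Completions in characteristic $p$}

\subsection{}\label{centre} The ring $R$ maps to a localised ring of integers of a number field, and infinitely many primes split completely in that field. So there are homomorphisms $R \to \F_p$. Fix one, let $\kk = \overline{\F}_p$, and in this section write $H = H_\kk$ and $U = U_\kk$. Note that $p \equiv 1 \bmod |W|$ and that all the $\kappa_j$ now lie in $\F_p$. We identify representations of $W$ and its subgroups over $\C$ and over $\kk$.

The centre of $D(\h)$ is $\kk[V^{(1)}]$, generated by the $x^p$ and the $\partial_y^p$. Since $W$ acts by matrices over $\F_p$, the Frobenius twist $V^{(1)}$ is isomorphic to $V_\kk$ as a $W$-module. Put $Z = \kk[V^{(1)}]^W$, so that $\Spec Z = X$. For $S_n$ the next result is in \cite{BFG}.

\begin{prop}
The ring $Z$ is the centre of $H$ and of $U$, and $H$ is a finite $Z$-module.
\end{prop}

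\begin{proof}
Consider first $H_0$, and put $\mathsf{x} = x^p$, $\mathsf{y} = \partial^p$. Then $\mathsf{x}\mathsf{y} = E^p - E$. As $i$ runs through $p\ell$ consecutive integers, $\kappa_i$ takes each value in $\F_p$ exactly $\ell$ times. So (\ref{eq:xy}) gives $x^{p\ell} y^{p\ell} = (E^p - E)^\ell$, that is, $y^{p\ell} = \mathsf{y}^\ell$. Hence $H_0$ contains $Z_0 := \kk[\mathsf{x}^\ell, \mathsf{x}\mathsf{y}, \mathsf{y}^\ell]$.

It follows that $Z \subset \kk[V^{(1)}]^\Gamma \subset H_c(\Gamma,\h)$ for every $\Gamma$. Thus $Z \subset H$ by Proposition \ref{glue}. Passing to associated graded algebras shows that $H$ is finite over $Z$. Inverting $d = \prod_\Gamma \alpha_\Gamma^{p|\Gamma|} \in Z$ turns $H$ into $\D$ and $U$ into $e\D e$. These are Morita equivalent and have centre $Z[d^{-1}]$. A central element of $H$ or $U$ therefore lies in $Z[d^{-1}]$ and is integral over $Z$. It belongs to $Z$ because $Z$ is normal.
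\end{proof}

\subsection{Rank one}\label{rankone}
Let $\wh Z_0$ and $\wh H_0$ be the completions of $Z_0$ and $H_0$ at the origin of $\Spec Z_0$. Call $a \in \Z$ a \textit{break} if $\kappa_a = 0$ in $\F_p$. Any $p\ell$ consecutive integers contain exactly $\ell$ breaks, one in each residue class modulo $\ell$.

Since $E^p - E = \mathsf{x}\mathsf{y}$, Hensel's lemma gives orthogonal idempotents $f_a \in \wh H_0$, $a \in \Z/p\ell\Z$, with sum $1$, such that
\[
e_a f_a = f_a, \qquad (E-a) f_a \in \mathsf{x}\mathsf{y}\, \kk[[\mathsf{x}\mathsf{y}]]^\times f_a, \qquad x f_a = f_{a+1} x, \qquad y f_a = f_{a-1} y.
\]
Let $\Lambda \subset K(\Gamma)$ be the kernel of $\lambda : K(\Gamma) \to \F_p$. It has index $p$.

\begin{lem}
\begin{enumerate}
\item The algebra $\wh H_0$ has $\ell$ simple modules $L_1, \dots, L_\ell$. Their classes in $K(\Gamma)$ form a basis of $\Lambda$.
\item Let $a \le b < a + p\ell$ and let $r$ be the number of breaks in $(a,b]$. Then $f_b \wh H_0 f_a$ is isomorphic, as a $\wh Z_0$-module, to the module of $\eta^r$-semi-invariants in $\kk[[\mathsf{x},\mathsf{y}]]$. In particular, each $f_a$ is primitive.
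\end{enumerate}
\end{lem}

\begin{proof}
$(1)$ Let $a_1 < \dots < a_{\ell+1} = a_1 + p\ell$ be consecutive breaks. Let $L_i$ have basis $v_a$, $a_i \le a < a_{i+1}$, where $\Gamma$ acts on $v_a$ by $\eta^a$ and
\[
x v_a = v_{a+1}, \qquad y v_a = \ell\kappa_a v_{a-1}, \qquad v_{a_{i+1}} := 0.
\]
Then $f_a L_i = \kk v_a$ for $a$ in this range, so the $L_i$ are simple and pairwise non-isomorphic. On any simple module $y^{p\ell} = 0$ and $E^p = E$. Such a module therefore contains a vector $v = f_a v \ne 0$ with $yv = 0$ and $Ev = av$. By (\ref{eq:xy}) with $m = 1$, $a$ is a break, say $a = a_i$. The module is then a simple quotient of $\kk[x]v$ on which $x$ is nilpotent, and so it is $L_i$.

We have $[L_i] = \beta_{a_{i+1}} - \beta_{a_i}$, which lies in $\Lambda$. The $a_i$ with $i \le \ell$ are distinct modulo $\ell$, so $[L_1], \dots, [L_{\ell-1}], \delta$ is a basis of $K(\Gamma)$. Since $\sum_i [L_i] = p\delta$, the $[L_i]$ span a sublattice of index $p$. This must be $\Lambda$.

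$(2)$ Put $m = p\ell - (b-a)$. The module $f_b \wh H_0 f_a$ is generated by $x^{b-a} f_a$ and $y^m f_a$. Left multiplication by $x^m$ is injective and $\wh Z_0$-linear. It sends the first generator to $\mathsf{x}^\ell f_a$. There are $\ell - r$ breaks in $(a-m,a]$, so by (\ref{eq:xy}) it sends the second to a unit multiple of $(\mathsf{x}\mathsf{y})^{\ell-r} f_a$. Dividing by $\mathsf{x}^{\ell-r}$, we obtain the module generated by $\mathsf{x}^r$ and $\mathsf{y}^{\ell-r}$, as claimed.
\end{proof}

\subsection{}\label{local} Let $\Gamma \in \A$ or $\Gamma = 1$. We say that $\xi \in X_\Gamma$ is \textit{general} if it is the image of a vector $(b,b^*) \in (V^{(1)})^\Gamma$ such that the stabiliser of $b$ is $\Gamma$. The general points form a dense open subset of $X_\Gamma$. Write $\wh Z_\xi$, $\wh H_\xi$ and $\wh U_\xi$ for the completions at $\xi$.

For a complex $N$ of $H$-modules with finite dimensional cohomology, let $\ch N \in K(W)$ be its class as a virtual $W$-module. Let $\reg \in K(W)$ be the regular character. The next theorem is the analogue of the main theorem and corollary of \cite{Be}. Compare also \cite{BM}, where the isomorphism of \cite{BE} is used in characteristic $p$.

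\begin{thm}
Let $\xi \in X_\Gamma$ be general. If $\Gamma = 1$ then $\wh H_\xi$ has a unique simple module, and its character is $p^n \reg$. If $\Gamma \in \A$ then $\wh Z_\xi = \wh Z_0[[u]]$, where $u = (u_1, \dots, u_{2n-2})$, and there are isomorphisms of $\wh Z_\xi$-algebras
\[
\wh H_\xi \simeq \Mat_{|W/\Gamma|\,p^{n-1}} \big( \wh H_0[[u]] \big), \qquad \wh U_\xi \simeq \Mat_{p^{n-1}} \big( e_0 \wh H_0 e_0 [[u]] \big).
\]
The simple $\wh H_\xi$-module corresponding to $L_i$ has character $p^{n-1} \Ind_\Gamma^W [L_i]$.
\end{thm}

\begin{proof}
Let $A$ be the completion of $\kk[\h^{(1)}]^W$ at the image of $b$. Since $\h/\Gamma \to \h/W$ is \'etale at $b$, this is also the completion of $\kk[\h^{(1)}]^\Gamma$. Denote base change to $A$ by a subscript. The ring $\kk[\h] \otimes_{\kk[\h^{(1)}]^W} A$ is a product of complete local rings, indexed by the orbit of $b$. Let $\varepsilon$ be the idempotent belonging to $b$. It commutes with $D(\hreg) \rtimes \Gamma$, and $\varepsilon w \varepsilon = 0$ for $w \notin \Gamma$.

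The conjugates of $\varepsilon$ under $W$ are orthogonal and sum to $1$. Hence $H_A \simeq \Mat_{|W/\Gamma|}(\varepsilon H_A \varepsilon)$, and every $H_A$-module $M$ equals $\Ind_\Gamma^W(\varepsilon M)$ as a $W$-module. The $\alpha_{\Gamma'}$ with $\Gamma' \ne \Gamma$ are invertible at $b$, so the inclusion $H \subset N_\Gamma$ gives $\varepsilon H_A \varepsilon \subset H_c(\Gamma,\h)_A$. (For $\Gamma = 1$, take $N_\Gamma = \D$.) This is an equality because $\varepsilon D_y \varepsilon = \varepsilon D_y^\Gamma$. On centres it is induced by the inclusion $Z \subset \kk[V^{(1)}]^\Gamma$.

The idempotents $e$ and $\varepsilon e_0$ are equivalent, since
\[
e\, (\varepsilon e_0)\, e = |W/\Gamma|^{-1} e, \qquad (\varepsilon e_0)\, e\, (\varepsilon e_0) = |W/\Gamma|^{-1} \varepsilon e_0.
\]
So $U_A \simeq e_0 H_c(\Gamma,\h)_A\, e_0$. Now complete at $\xi$. The Weyl algebra $D(\h^\Gamma)$ commutes with $\Gamma$ and is Azumaya of degree $p^{\dim \h^\Gamma}$, so it becomes a matrix algebra of that size. All the statements follow.
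\end{proof}

\subsection{The Euler form}\label{euler}
Let $\Gamma \in \A$ and let $\xi \in X_\Gamma$ be general. By Theorem \ref{local} and Lemma \ref{rankone}, the Grothendieck group of finite length $\wh H_\xi$-modules is identified with $\Lambda$, in such a way that
\begin{equation}\label{eq:ch}
\ch N = p^{n-1} \Ind\, [N].
\end{equation}
We need to describe the form $(\cdot,\cdot)$ on $\Lambda$ categorically. The Euler form $\mathsf{e}(M,N) = \sum_i (-1)^i \dim \Ext^i(M,N)$ vanishes on pairs of finite length modules when $n > 1$, so we let $M$ spread along the leaf.

Let $\pp \subset \wh Z_\xi$ be the ideal of the singular locus, so that $\wh Z_\xi/\pp = \kk[[u]]$. Let $z = (z_1, \dots, z_{2n-2})$ be any elements of $\wh Z_\xi$ whose images form a regular system of parameters of $\wh Z_\xi/\pp$. Suppose that the cohomology of $M \in D^b(\wh H_\xi\mmod)$ is killed by a power of $\pp$. Then the Koszul complex $\Kos(z,M)$ has finite length cohomology.

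\begin{lem}
For such $M$, and for $N$ with finite length cohomology, $\mathsf{e}(M,N) = ([\Kos(z,M)],[N])$. The classes $[\Kos(z,M)]$ span $\Lambda$.
\end{lem}

\begin{proof}
We may replace $\wh H_\xi$ by $\wh H_0[[u]]$. Both sides are additive in $M$ and $N$. Modulo a nilpotent ideal, the quotient of $\wh H_0[[u]]$ by $\pp$ is a product of matrix algebras over the regular local ring $\kk[[u]]$. By d\'evissage it therefore suffices to take $M = L_i[[u]]$ and $N = L_j$. Then $\Kos(z,M) \simeq L_i$ and $\Ext^\bullet(M,N) = \Ext^\bullet_{H_0}(L_i,L_j)$. With $V_0 = \kk x \oplus \kk y$ we have the projective resolution
\[
0 \to H_0 \otimes_\Gamma (\wedge^2 V_0 \otimes L_i) \to H_0 \otimes_\Gamma (V_0 \otimes L_i) \to H_0 \otimes_\Gamma L_i \to L_i \to 0,
\]
which is exact because its associated graded is a Koszul complex. Hence $\mathsf{e}(M,N) = \langle (2 - \eta - \eta^{-1})[L_i],[L_j] \rangle$.
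\end{proof}

\subsection{Determinants}\label{det}
A finitely generated $Z$-module $M$ has a determinant $\cl(M) \in \Cl(X) = W^\vee$, which is multiplicative in short exact sequences. For a representation $\rho$ of $W$ we have $\cl((\kk[V^{(1)}] \otimes \rho)^W) = \det \rho^*$. The formula
\[
\mathsf{d}(M,N) = \prod_i \cl(\Ext^i_H(M,N))^{(-1)^i}
\]
defines a pairing $K_0(H) \times K_0(H) \to W^\vee$.

\begin{lem}
If $\sigma,\tau \in K(W)$ have dimensions $0$ and $1$ respectively, then $\mathsf{d}(P_\sigma,P_\tau) = \det \sigma$.
\end{lem}

\begin{proof}
We show that $\mathsf{d}(P_\sigma,P_\tau) = \det(\sigma \otimes \tau^*) = (\det\sigma)^{\dim\tau} (\det\tau)^{-\dim\sigma}$ for all $\sigma$ and $\tau$. We may assume that both are actual representations. The order filtration on $\Hom_H(P_\sigma,P_\tau)$ has associated graded module $(\kk[V] \otimes \sigma^* \otimes \tau)^W$. On $Z$ this filtration comes from a grading, so the Rees ring of $Z$ is a polynomial ring $Z[\hbar]$. The specialisations of the Rees module at $\hbar = 0$ and $\hbar = 1$ have the same class in $G_0(Z)$, by homotopy invariance. Hence they have the same determinant.

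Now $\kk[V] \simeq \kk[V^{(1)}] \otimes T \otimes T^*$ equivariantly, where $T = \kk[\h]/(x^p : x \in \h^*)$. The representation $T \otimes T^*$ has trivial determinant, and its dimension is $p^{2n} \equiv 1 \bmod |W|$. The formula follows.
\end{proof}

\section{Equivalences between rational Cherednik algebras}

\subsection{}\label{necessity} We are now able to show that the conditions in Theorem \ref{intro} $(1)$ and $(2)$ are necessary.

\begin{thm}
If $H_c(W)$ and $H_{c'}(W')$ are derived equivalent, there is an admissible $\varphi$ such that $q_\Gamma(c)$ and $q_\Gamma(c' \circ \varphi)$ are proportional for all $\Gamma \in \A$. If the algebras are isomorphic, then $\varphi$ can be chosen so that $c = \chi \cdot (c' \circ \varphi)$ for some $\chi \in W^\vee$.
\end{thm}

\begin{proof}
Let $F$ and $\Phi$ be as in (\ref{spread}). Define $\Theta : K(W) \to K(W')$ by $\langle \Phi\sigma, \Theta\rho \rangle = \langle \sigma,\rho \rangle$. Say that $\Gamma \in \A$ and $\Gamma' \in \A'$ are \textit{matched} if $\Theta$ maps $\Ind K(\Gamma)_\Q$ onto $\Ind K(\Gamma')_\Q$. In that case there is a unique isomorphism $\theta : K(\Gamma)_\Q \to K(\Gamma')_\Q$ satisfying the equivalent identities
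\begin{equation}\label{eq:theta}
\Theta \circ \Ind = \Ind \circ\, \theta, \qquad \Res \circ\, \Phi^{-1} = \theta^T \circ \Res.
\end{equation}
Both restriction maps are surjective, so $\theta$ is an isomorphism $K(\Gamma) \to K(\Gamma')$.

There are finitely many matched pairs. Enlarge $R$ so that Lemma \ref{spread} applies, and so that each of the finitely many numbers
\begin{equation}\label{eq:units}
\lambda'_{\Gamma'}(\theta \eta^j) \pm \lambda_\Gamma(\eta^j)
\end{equation}
is either zero or a unit of $R$. Choose $R \to \F_p \subset \kk$ as in (\ref{centre}).

The complex $\mathsf{T} = F_\kk^{-1}(H'_\kk)$ is a tilting complex, and $H^i(F_\kk M) = \Hom(\mathsf{T},M[i])$. The action of $Z$ on $\mathsf{T}$ defines an isomorphism of centres $Z \simeq Z'$, over which $F_\kk$ is linear \cite{Ri}. Let $\psi : X \to X'$ be the corresponding isomorphism and let $\varphi$ be given by Lemma \ref{lift}. In particular $n = n'$. For $\xi \in X$, flat base change shows that $\mathsf{T} \otimes_Z \wh Z_\xi$ is again a tilting complex. It defines a $\wh Z_\xi$-linear equivalence
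\[
F_\xi : D^b(\wh H_\xi\mmod) \stackrel{\sim}{\longrightarrow} D^b(\wh H'_{\psi(\xi)}\mmod).
\]
If $N$ has finite length cohomology, then $F_\xi N$ and $F_\kk N$ have the same cohomology. Since $\mathsf{e}(P_\sigma,N) = \langle \sigma, \ch N \rangle$ and $F_\kk$ preserves Euler forms, we obtain
\begin{equation}\label{eq:chF}
\ch F_\xi N = \Theta(\ch N).
\end{equation}

First take $\xi$ such that $\xi$ and $\psi(\xi)$ are general for the trivial subgroup. Theorem \ref{local} and (\ref{eq:chF}) give $\Theta(\reg) = \pm \reg$. Replacing $F$ by $F[1]$ if necessary, we assume that the sign is $+$. This is harmless, since both signs occur in (\ref{eq:units}). As $\dim \sigma = \langle \sigma, \reg \rangle$, the map $\Phi$ now preserves dimensions.

Next let $\Gamma \in \A$ and $\Gamma' = \varphi(\Gamma)$. Since $\psi(X_\Gamma) = X'_{\Gamma'}$, we can choose $\xi \in X_\Gamma$ such that both $\xi$ and $\psi(\xi)$ are general. By (\ref{eq:ch}) and (\ref{eq:chF}), $\Theta(\Ind \Lambda) = \Ind \Lambda'$. Thus $\Gamma$ and $\Gamma'$ are matched, and $\theta$ restricts to the isomorphism $\Lambda \to \Lambda'$ induced by $F_\xi$. Identify $\Gamma'$ with $\Gamma$ by means of $\varphi$. Then $\eta_{\Gamma'} = \eta^{\pm 1}$, so the two forms $(\cdot,\cdot)$ agree, and $\lambda' = \lambda'_{\Gamma'}$ is the linear form attached to $c' \circ \varphi$. We check the hypotheses of Lemma \ref{lattice}.

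(a) Since $\Ind \delta = \reg$, we have $\theta\delta = \delta$. Modulo $p$, the forms $\lambda' \circ \theta$ and $\lambda$ have the same kernel $\Lambda$, and both take the value $1$ on $\delta$. So they agree modulo $p$. By the choice of $R$ in (\ref{eq:units}), they agree over $\C$.

(b) The isomorphism $\wh Z_\xi \simeq \wh Z'_{\psi(\xi)}$ preserves the ideal $\pp$ of the singular locus. The functor $F_\xi$ is linear over it, so it preserves the class of complexes $M$ considered in (\ref{euler}) and commutes with $\Kos(z,-)$. It also preserves $\mathsf{e}$. By Lemma \ref{euler}, $\theta$ preserves $(\cdot,\cdot)$ on $\Lambda$. Since $\Lambda$ has finite index, it does so on $K(\Gamma)$.

(c) The functor $F_\kk$ is $Z$-linear, so it preserves the pairing $\mathsf{d}$. Let $\sigma \in K(W)$ have dimension zero and let $\tau$ be the trivial character. Then $\Phi\sigma$ and $\Phi\tau$ have dimensions $0$ and $1$. Lemmata \ref{det} and \ref{lift} give $(\det \Phi\sigma) \circ \varphi = \det \sigma$. Every $\rho \in P$ equals $\Res \Phi\sigma$ for some such $\sigma$, and then $\theta^T \rho = \Res \sigma$ by (\ref{eq:theta}). Hence $\det \theta^T \rho = \det \rho$.

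The first assertion now follows from Lemma \ref{lattice}. Suppose that $F$ comes from an isomorphism of algebras. Then $\Phi(\reg) = \reg$, because $P_{\reg}$ is the free module of rank one. In particular no shift was needed above. By (\ref{eq:theta}) we get $\theta^T \delta = \delta$, which says that $\theta$ preserves dimensions. Lemma \ref{lattice} provides a character $\chi_\Gamma$ for each $\Gamma \in \A/W$, and by (\ref{eq:stanley}) these are the restrictions of a single $\chi \in W^\vee$.
\end{proof}

\subsection{Spherical subalgebras}\label{spherical}
The algebra $U_c(W)$ can have infinite global dimension. For it we use indecomposable projective modules in place of Grothendieck groups.

\begin{thm}
If $U_c(W) \simeq U_{c'}(W')$, there is an admissible $\varphi$ such that $\kappa_\Gamma(c) = \kappa_\Gamma(c' \circ \varphi)$ for all $\Gamma \in \A$.
\end{thm}

\begin{proof}
The $R$-algebras $U_R$ and $U'_R$ are finitely generated, so the isomorphism and its inverse are defined over $R$ once $R$ is large. Write $\kappa'_j$ for the numbers attached to $c' \circ \varphi$. We enlarge $R$ so that, for all admissible $\varphi$ and all $\Gamma$, each of the numbers
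\[
(\kappa_i - \kappa_j) - (\kappa'_{i'} - \kappa'_{j'}), \qquad 1 \le i,j,i',j' \le \ell,
\]
is zero or a unit. Choose $R \to \F_p$. By Proposition \ref{centre} we get an isomorphism $\psi : X \to X'$, and Lemma \ref{lift} gives $\varphi$. Fix $\Gamma$, and choose $\xi \in X_\Gamma$ with $\xi$ and $\psi(\xi)$ general. The map $\Cl(X) \to \Cl(\wh Z_\xi) = \Gamma^\vee$ is onto, so $\psi$ acts on the local class groups through $\varphi$.

Let $g \in \wh U_\xi$ be a primitive idempotent. We compute $\wh U_\xi\, g$ as a $\wh Z_\xi$-module. Up to conjugacy, $g$ is a diagonal matrix unit times some $f_a$ with $\ell \mid a$. Suppose first that $a = 0$. For $1 \le j \le \ell$ let $t_j \in \{0, \dots, p-1\}$ represent $-\kappa_j$. The breaks in $(0,p\ell]$ are the numbers $j + \ell t_j$. So for $0 \le m < p$ the interval $(0,\ell m]$ contains $r(m) = \#\{ j : t_j < m \}$ breaks. By Theorem \ref{local} and Lemma \ref{rankone},
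\[
\wh U_\xi\, g \simeq \bigoplus_{m=0}^{p-1} \big( M_{\eta^{r(m)}} \big)^{\oplus p^{n-1}}.
\]
Arrange the $t_j$ as $t_{(1)} \le \dots \le t_{(\ell)}$ and put $t_{(\ell+1)} = t_{(1)} + p$. The multiplicity of $M_{\eta^i}$ is then $p^{n-1} \mu(\eta^i)$, where
\[
\mu(\eta^i) = t_{(i+1)} - t_{(i)}, \qquad 1 \le i \le \ell.
\]
Thus $\mu$ lists, in cyclic order, the gaps between the points $-\kappa_j$ on the circle $\Z/p\Z$. Another choice of $a$ rotates the list. By the Krull--Schmidt theorem, the function $\mu$ on $\Gamma^\vee$ is an invariant of the $\wh Z_\xi$-algebra $\wh U_\xi$, up to translation.

Replacing $\eta$ by $\eta^{-1}$ in (\ref{para}) replaces $\kappa_j$ by a constant minus $\kappa_{\ell+1-j}$. This reverses both the order of the gaps and the order of the characters, so it leaves $\mu$ unchanged up to translation. We may therefore compute the invariant of $\wh U'_{\psi(\xi)}$ using $\eta$ and the $\kappa'_j$, whether $\eta_{\varphi(\Gamma)} \circ \varphi$ is $\eta$ or $\eta^{-1}$.

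A multiset in $\Z/p\Z$ is determined up to translation by its cyclic sequence of gaps. Hence there is a permutation $\pi$ with $\kappa_i - \kappa_j = \kappa'_{\pi(i)} - \kappa'_{\pi(j)}$ in $\F_p$, for $1 \le i,j \le \ell$. By the choice of $R$ these equations hold in $\C$. The two multisets have the same sum, so they are equal.
\end{proof}

\subsection{The converse}\label{converse}
A parameter is \textit{spherical} if $H = HeH$, in which case $H$ and $U$ are Morita equivalent. We use two known results.
\begin{enumerate}
\item[(A)] The parameter $c$ is spherical if and only if $U_c(W)$ has finite global dimension \cite[Theorem 5.5]{Et}.
\item[(B)] Say that $c$ and $c'$ have \textit{integral difference} if $\lambda_\Gamma - \lambda'_\Gamma$ takes values in $\Z$ for every $\Gamma$. In this case $H_c(W)$ and $H_{c'}(W)$ are derived equivalent \cite[Theorem 1.1]{Lo1}.
\end{enumerate}
In \cite{Lo1} the space of parameters is identified with $H^2(Y^{\reg},\C)$, where $Y$ is a $\Q$-factorial terminalisation of $V/W$. The numbers $\lambda_\Gamma(\eta^j)$, $0 < j < \ell$, become the degrees on the exceptional curves, and the hypothesis is that the difference lies in the image of $\mathrm{Pic}(Y^{\reg})$. This is the condition in (B). Indeed, the exceptional divisors span the sum of the lattices $Q$, and $\Cl(V/W) = W^\vee$ maps onto the sum of the groups $P/Q$ by (\ref{eq:stanley}).

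The group $\mathfrak{S} = \prod_{\Gamma \in \A/W} S_{\ell_\Gamma}$ acts on parameters by permuting $\kappa_1, \dots, \kappa_\ell$, and it preserves integral differences. By Corollary \ref{glue} and (A),
\begin{equation}\label{eq:morita}
\text{if $c$ is spherical and $\pi \in \mathfrak{S}$, then $H_c(W)$ and $H_{\pi c}(W)$ are Morita equivalent.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{intro}]
The conditions are necessary by Theorems \ref{necessity} and \ref{spherical}. Those in $(2)$ and $(3)$ are sufficient by (\ref{obvious}) and Corollary \ref{glue}.

For $(1)$ we may assume, by (\ref{obvious}), that $W' = W$ and $\varphi$ is the identity. The condition then says that $c'$ and $\pi c$ have integral difference for some $\pi \in \mathfrak{S}$. The algebra $H$ is simple when the parameter is very general \cite{BEG1,BC}. So a relation $1 = \sum_i a_i e b_i$ holds over the field of rational functions in the parameters, and the spherical parameters contain a non-empty Zariski open set. There is therefore a spherical $c_1$ having integral difference with $c$. Now pass from $c$ to $c_1$ by (B), from $c_1$ to $\pi c_1$ by (\ref{eq:morita}), and from $\pi c_1$ to $c'$ by (B).
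\end{proof}

\begin{proof}[Proof of Corollary \ref{intro}]
The condition is necessary for $H_c(W)$ and $H_{c'}(W')$ to be Morita equivalent, by Theorem \ref{necessity}. For sufficiency, note that a simple $H_c(W)$ is spherical and that simplicity is a Morita invariant. By (\ref{eq:morita}) and (\ref{obvious}), the Morita class of $H_c(W)$ is thus unchanged by any sequence of elements of $\mathfrak{S}$ and twists by characters. Twisting by the character that is $\eta$ on one class $\Gamma$, and trivial on the others, replaces $(\kappa_1, \dots, \kappa_\ell)$ by $(\kappa_2, \dots, \kappa_\ell, \kappa_1 + 1)$, up to a common constant. Together with $\mathfrak{S}$, these twists generate all permutations and integral translations of the $\kappa_j$. This proves sufficiency.

In that case both algebras are simple, so their spherical subalgebras are Morita equivalent as well. Conversely, if $U_{c'}(W')$ is Morita equivalent to $U_c(W)$, then $c'$ is spherical by (A). So $H_{c'}(W')$ is Morita equivalent to $H_c(W)$.
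\end{proof}

\begin{example}
Let $W$ be a Coxeter group. Every $\Gamma = \{1,s\}$ has $\kappa_2 - \kappa_1 = \frac12 + c(s)$, and the two elements of $q_\Gamma(c)$ have ratio $-\exp(2\pi\sqrt{-1}\,c(s))$. Let $c_1, \dots, c_r$ be the values of $c$ on the conjugacy classes of reflections. Each equivalence relation in Theorem \ref{intro} is generated by the admissible automorphisms of $W$, which permute the $c_i$, together with the following moves.

\begin{center}
\begin{tabular}{l|l}
relation & moves, applied to one $c_i$ at a time \\
\hline\hline
$H_c \simeq H_{c'}$ & $c_i \mapsto -c_i$ \\
$U_c \simeq U_{c'}$ & $c_i \mapsto -1-c_i$ \\
$H_c$, $H_{c'}$ derived equivalent & $c_i \mapsto -c_i$, \ $c_i \mapsto c_i + 1$
\end{tabular}
\end{center}

\noindent For $S_n$ we have $r=1$, and $H_c$ is simple unless $c$ is a fraction with denominator in $\{2,\dots,n\}$ \cite{BEG1}. This gives the statements in the introduction. Among the irreducible groups with $r=2$, an admissible automorphism exchanges $c_1$ and $c_2$ for $F_4$ and for $I_2(m)$ with $m$ even. There is none for $B_n$ with $n \ge 3$, where the two classes have different sizes.
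\end{example}

\end{document}
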